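\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
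\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\HO}{HO}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{On the $p$-adic nowhere density of isogeny classes of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime, and let $K$ be a closed, discretely valued subfield of $\C_p$ whose residue field is infinite or has degree at least $5g^2$ over $\F_p$. Let $X$ and $Z$ be the bases of two families of $g$-dimensional abelian varieties, where $X$ is smooth over $K$, the first family has maximal variation, and $\dim Z<\dim X$.

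We prove that the points of $X(K)$ which are geometrically isogenous to a point of $Z$ are nowhere dense in $X(K)$. There is no hypothesis on the isogenies, on the Newton polygon, or on the type of reduction. This proves the discretely valued form of the $p$-adic nowhere density conjecture for Hecke orbits, for every Shimura datum of Hodge type and every prime. As an application, a congruence at one place of bounded ramification can prevent an abelian variety over a number field from being isogenous to a Jacobian. This answers a question of Shankar and Tsimerman. Over $\C_p$ itself we obtain the conjecture for prime-to-$p$ Hecke orbits only.
\end{abstract}
\maketitle

\section{\bf Introduction}\label{sec:intro}

Katz and Oort asked whether there are abelian varieties over $\overline\Q$ which are isogenous to no Jacobian. They exist in every dimension $g\geq4$, by \cite{CO12,Tsi12,MZ20}, and the proofs in these papers are global. Here we study the local form of the question: in the topology given by a single place, how are the abelian varieties isogenous to a member of a given family distributed?

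Let $\Sh$ be a Shimura variety of Hodge type with group $\mathsf G$, and let $Z$ be a closed subvariety with $\dim Z<\dim\Sh$. The \emph{Hecke orbit} $\HO(Z)$ is the union of the images of $Z$ under the Hecke correspondences attached to all elements of $\mathsf G(\mathbb A_f)$.

\subsubsection*{The archimedean picture}
By real approximation, the Hecke orbit of a single point is already dense in $\Sh(\C)$. No open condition at an archimedean place can keep a point out of $\HO(Z)$.

\subsubsection*{The $p$-adic picture}
Here the opposite is expected. The following statement was formulated by Fu \cite[Conjecture 1.3]{Fu25}, and is described as folklore in \cite{Fu26a}.

\begin{conjecture}\label{conj:Fu}
The set $\HO(Z)$ is nowhere dense in $\Sh(\C_p)$.
\end{conjecture}

One can equally ask whether $\HO(Z)\cap\Sh(K)$ is nowhere dense in $\Sh(K)$ when $K\subset\C_p$ is discretely valued. Neither statement formally implies the other. The second is the one which governs congruence conditions over number fields of bounded ramification. Shankar and Tsimerman \cite{ST21} construct abelian varieties over function fields which avoid $\HO(Z)$ by imposing strong local conditions. In a footnote to \cite[\S1.2.1]{ST21} they raise the question of whether such conditions exist over number fields.

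There are two obstacles. A $K$-point of $\HO(Z)$ may come from a point of $Z$ which is arbitrarily ramified over $K$. Moreover, infinitely many translates of $Z$ can meet a given ball, and $p$-power isogenies distort distances without bound.

\subsection{Main contributions}
We settle the discretely valued problem, for arbitrary families. Let $K_0$ be the completion of the maximal unramified extension of $\Q_p$. If $X$ is a variety over a subfield $K$ of $\C_p$, we say that $x\in X(\C_p)$ has \emph{ramification at most $e$} if $x\in X(L)$ for some field $L\subset\C_p$ which contains $K$ and has degree at most $e$ over $K_0$. An abelian scheme over a smooth connected variety has \emph{maximal variation} if its Kodaira--Spencer map is injective at the generic point.

\begin{thmx}\label{thm:A}
Let $K\subset\C_p$ be a closed, discretely valued subfield whose residue field has degree at least $5g^2$ (possibly infinite) over $\F_p$. Let $\cB\to X$ be an abelian scheme of relative dimension $g$ and of maximal variation over a smooth connected $K$-variety. Let $\cB'\to Z$ be an abelian scheme over a $\C_p$-variety with $\dim Z<\dim X$. Let $I\subset X(\C_p)$ be the set of $x$ such that $\cB_x$ is isogenous over $\C_p$ to a fibre of $\cB'$, and let $I_e\subset I$ be the subset of points of ramification at most $e$.

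Then, for every $e$, the closure of $I_e$ in $X(\C_p)$ meets $X(K)$ in a nowhere dense subset of $X(K)$. This subset has measure zero if $[K:\Q_p]<\infty$. In particular, $I\cap X(K)$ is nowhere dense in $X(K)$.
\end{thmx}

For isogenies of degree prime to $p$, no bound on the ramification is needed.

\begin{thmx}\label{thm:B}
In the situation of Theorem \ref{thm:A}, suppose that $\cB$ and $\cB'$ are principally polarized. Then the set of $x\in X(\C_p)$ such that $\cB_x$ admits an isogeny of degree prime to $p$ to a fibre of $\cB'$ is nowhere dense in $X(\C_p)$.
\end{thmx}

\begin{corx}\label{cor:C}
Let $\Sh$ be a Shimura variety of Hodge type of sufficiently small level, let $p$ be any prime, and let $Z\subset\Sh_{\C_p}$ be a closed subvariety with $\dim Z<\dim\Sh$.
\begin{enumerate}
\item For every finite extension $K$ of $K_0$ containing the reflex field, $\HO(Z)\cap\Sh(K)$ is nowhere dense in $\Sh(K)$. The same holds for finite extensions of $\Q_p$ which contain the reflex field and have sufficiently large residue degree.
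\item The prime-to-$p$ Hecke orbit of $Z$ is nowhere dense in $\Sh(\C_p)$.
\end{enumerate}
\end{corx}

The next statement provides the local conditions asked for in \cite{ST21}. We write $\cA$ for the moduli scheme of principally polarized abelian varieties of dimension $g$ with level $n$ structure, where $n\geq3$ is prime to $p$.

\begin{corx}\label{cor:D}
Let $Z\subset\cA_{\overline\Q}$ be a closed subvariety of positive codimension, for instance the closure of the Torelli locus when $g\geq4$. Let $e\geq1$. Every non-empty open subset of $\cA(W(\overline\F_p))$ contains a point $x_1$ for which there is an integer $N$ with the following property. If $x$ is a point of $\cA$ over a number field, and $x\equiv x_1\pmod{p^N}$ at a place above $p$ of ramification index at most $e$, then $x$ is not isogenous over $\overline\Q$ to any point of $Z$.
\end{corx}

\begin{remark}
We do not prove Conjecture \ref{conj:Fu} in general. It would follow if the balls avoiding $I_e$ in Theorem \ref{thm:A} could be chosen independently of $e$, and our argument does not give this.
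\end{remark}

\begin{remark}
Some hypothesis on the size of $K$ is necessary. The automorphism group of a supersingular formal group acts transitively on the $W(\F_{p^2})$-points of the Lubin--Tate disc, as one sees from \cite{GH94}. Hence the isogeny class of one elliptic curve can be dense in an open subset of the $\Q_{p^2}$-points of a modular curve. We have not optimized the constant $5g^2$.
\end{remark}

\subsection{Related results}
As observed in \cite{Fu25}, nowhere density of the Hecke orbit of a point on a PEL Shimura variety with good reduction follows from the work of Maulik--Poonen \cite{MP12}. Fu \cite{Fu25} proves density theorems for points of large $p$-adic monodromy in formal neighbourhoods, and deduces nowhere density statements under additional hypotheses. In \cite{Fu26a} the conclusion of Conjecture \ref{conj:Fu} is proved for Shimura varieties which are globally uniformized by Drinfeld's space. In \cite{Fu26b} it is shown that a local analogue for rigid analytic curves is false. For prime-to-$p$ isogenies over function fields, there is also unpublished work of Poonen, reported in \cite{ST21}.

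Our proof has two parts, one for each of the obstacles above. The first is Theorem \ref{thm:descent}. It says that, after changing the point of $Z$ within its isogeny class, the kernel of the isogeny has boundedly many conjugates under wild inertia. The idea of realizing Galois conjugates as Hecke translates, and then using monodromy, comes from the work of Edixhoven--Yafaev \cite{EY03}; see also Orr \cite{Orr15} for a fixed isogeny class. Here the isogeny class varies, and nothing is assumed about the size of the $p$-adic Galois image.

The second part is a dimension count for the relative position of the Hodge filtration and its Frobenius iterates. Isogeny invariants of this kind are the source of Buium's isogeny covariant differential modular forms \cite{Bui00}. Buium and Vasiu \cite{BV22} develop them for $\cA$ over unramified rings, and use them to bound the locus of decomposable isogeny classes. We replace invariant theory by the dimension theory of Lipshitz's subanalytic sets, which lets us treat ramified fields and degenerating families together.

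\subsection{Organization of paper}
Section \ref{sec:periods} defines the invariant and collects the results we quote. Section \ref{sec:Gm} proves a lemma on Frobenius conjugates and illustrates it on the multiplicative group. Section \ref{sec:result} states the result on fields of definition, and Section \ref{sec:proof} proves it. Section \ref{sec:main} proves the theorems above.

\subsection{Conventions}
\subsubsection*{Fields}
We write $\cO=\cO_{\C_p}$, $k=\overline\F_p$, $W=W(k)$ and $K_0=W[1/p]$. The algebraic closure of $K_0$ in $\C_p$ is denoted by $\Omega$. We fix a homomorphism $\Q\to\overline\Q_p^\times$, $r\mapsto p^r$, sending $1$ to $p$. Its image generates a totally ramified extension of $\Q_p$. We may therefore fix a continuous automorphism $w$ of $\C_p$ which fixes every $p^r$ and induces $a\mapsto a^p$ on $k$.

\subsubsection*{Abelian varieties}
The abelian variety attached to a point $z$ of $\cA$ is $A_z$. Isogenies are not required to respect polarizations. We write $\Gr$ for the Grassmannian of $g$-planes in $\C_p^{2g}$.

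\section{\bf Periods of abelian varieties with arbitrary reduction}\label{sec:periods}

In this section we attach to an abelian variety over $\C_p$ a configuration of subspaces which depends only on its isogeny class.

\subsection{A $1$-motive with good reduction}
Let $A$ be an abelian variety of dimension $g$ over $\C_p$. Its Raynaud uniformization \cite{BL91} consists of an extension $G$ of an abelian scheme by a split torus $T$ over $\cO$, and a lattice $u\colon P\to G(\C_p)$, such that $A^{\rm an}=G^{\rm an}/u(P)$. These data form an additive functor of $A$. We have a functorial decomposition
\[
G(\C_p)=G(\cO)\times\{p^\nu:\nu\in X_*(T)\otimes\Q\}.
\]
Following \cite{Ray94}, let $u_0$ be the first component of $u$, and put $M(A)=[u_0\colon P\to G]$. This is a $1$-motive over $\cO$, and $A\mapsto M(A)$ is an additive functor. The $p$-divisible group $M(A)[p^\infty]$ has height $2g$ and dimension $g$.

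\begin{definition}
Let $\eps\in\Q$ with $0<\eps\leq1$, and let $\overline M$ be the special fibre of $M(A)$. We say that $A$ is \emph{$\eps$-constant} if there is an isomorphism
$M(A)\otimes\cO/p^\eps\cong\overline M\otimes_k\cO/p^\eps$ which lifts the identity of $\overline M$.
\end{definition}

We have $k=\varinjlim_{\eps\to0}\cO/p^\eps$, and $1$-motives and their homomorphisms are of finite presentation. Hence every $A$ is $\eps$-constant for some $\eps$. Moreover, after decreasing $\eps$, the isomorphism is unique and is compatible with any given homomorphism.

We will use the Serre--Tate theorem for $1$-motives \cite{BM19}: over an artinian local ring with residue field $k$, deforming a $1$-motive is equivalent to deforming its $p$-divisible group.

\begin{lemma}\label{lem:constant}
\begin{enumerate}
\item If $A$ is defined and semistable over an extension $L$ of $K_0$ of degree $e$, then $A$ is $e^{-2}$-constant.
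\item If $A$ is $\eps$-constant and $A\to A'$ is an isogeny of degree prime to $p$, then $A'$ is $\eps$-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the uniformization is defined over $L$. So $M(A)$ is defined over the ring of integers of $L(p^{1/e})$, whose uniformizer has valuation at least $e^{-2}$.

For (2), note that $\cO/p^\eps$ is a filtered union of artinian local $k$-algebras with residue field $k$. The two $1$-motives, the trivialization of the first, and the homomorphisms induced by the isogeny and by a quasi-inverse of degree prime to $p$ all descend to one of these algebras. Over it the two $p$-divisible groups are isomorphic, so both are trivial deformations. Now apply the Serre--Tate theorem.
\end{proof}

\subsection{The Frobenius iterates of the Hodge filtration}\label{sub:crystal}
Let $\DD$ be the contravariant Dieudonn\'e crystal \cite{BBM82}. Let $R$ be a $p$-adically complete, $p$-torsion free $\cO$-algebra, and let $H_1,H_2$ be $p$-divisible groups over $R/p$. A quasi-isogeny $H_1\to H_2$ modulo $p^\eps$ lifts uniquely modulo $p$. It therefore induces an isomorphism
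\begin{equation}\label{eq:crystal}
\DD(H_2)(R)[1/p]\xrightarrow{\ \sim\ }\DD(H_1)(R)[1/p],
\end{equation}
compatibly with composition and with base change.

Put $D(A)=\DD(\overline M[p^\infty])(W)\otimes_W\C_p$. Applying \eqref{eq:crystal} to the trivialization of $M(A)$ modulo a small power of $p$, we regard the Hodge filtration of $M(A)[p^\infty]$ as a $g$-dimensional subspace $\Fil(A)\subset D(A)$. Let $\varphi$ be the crystalline Frobenius. Then $\Phi=\varphi\otimes w$ is a $w$-semilinear automorphism of $D(A)$.

\begin{definition}
Fix $m\geq1$. We let $\kappa(A)\subset\Gr^m$ be the $\GL_{2g}(\C_p)$-orbit obtained from
\[
\bigl(\Fil(A),\Phi\Fil(A),\dots,\Phi^{m-1}\Fil(A)\bigr)
\]
by choosing a basis of $D(A)$.
\end{definition}

By functoriality, $\kappa(A)$ depends only on the isogeny class of $A$. The subspaces also have the following description. The conjugate $w^iM(A)$ has special fibre $\overline M^{(p^i)}$, and the Frobenius isogeny $\overline M\to\overline M^{(p^i)}$ induces the linearization of $\varphi^i$. So $\Phi^i\Fil(A)$ is the Hodge filtration of $w^iM(A)$, transported by this isogeny.

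\subsection{Charts at the boundary}\label{sub:charts}
We recall what we need from \cite[Chapter III and Theorems IV.5.7, IV.6.7]{FC90}. Choose a smooth proper toroidal compactification $\overline\cA$ of $\cA_W$. It has finitely many strata, among which we count the components of $\cA_W$. To a stratum of toric rank $r$ are attached the following objects.
\begin{itemize}
\item A smooth $W$-scheme $\Xi$ of finite type which classifies principally polarized $1$-motives with level $n$ structure and trivialized lattice. We write $\cM=[P\to\mathcal G]$ for the universal $1$-motive, and $T$ for its toric part.
\item A split torus $E$ of dimension $r(r+1)/2$, under which $\Xi$ is a torsor over a smooth $W$-scheme. It acts by translating the map $P\to\mathcal G$, through a homomorphism $E\to\Hom(P,T)$.
\item A relative torus embedding of $\Xi$, whose formal completion along its closed stratum is isomorphic to the formal completion of $\overline\cA$ along the given stratum.
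\end{itemize}
Let $\cA_\Xi\subset\cA(\C_p)$ be the open set of points which specialize into the stratum. The formal isomorphism gives an injective local analytic isomorphism $\xi\colon\cA_\Xi\to\Xi(\C_p)$, and $\cM_{\xi(z)}$ is the Raynaud uniformization of $A_z$. The image of $\xi(z)$ in the base of the torsor is integral. We can therefore write uniquely
\begin{equation}\label{eq:xi}
\xi(z)=p^{\nu(z)}\cdot\xi_0(z),\qquad \nu(z)\in X_*(E)\otimes\Q,\quad\xi_0(z)\in\Xi(\cO),
\end{equation}
and then $M(A_z)=\cM_{\xi_0(z)}$.

Polarizations and level structures lift in at most one way along nilpotent thickenings. This has two consequences. First, if $A_z$ is $\eps$-constant, then $\xi_0(z)$ modulo $p^\eps$ comes from a point of $\Xi(k)$. Second, by the Serre--Tate theorem, the completion of $\Xi$ at a $k$-point is a closed formal subscheme of the deformation space of the corresponding $p$-divisible group.

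\subsection{Subanalytic sets}
Consider the valued field $\C_p$ together with the functions on $\cO^a\times\mathfrak m^b$ given by Lipshitz's separated power series \cite{Lip93}, where $\mathfrak m$ is the maximal ideal of $\cO$. These include the elements of $\C_p\langle x_1,\dots,x_a\rangle$ and of $W\langle x_1,\dots,x_a\rangle[[y_1,\dots,y_b]]$. A subset of a variety over $\C_p$ is \emph{subanalytic} if it is definable in this structure, and a map is subanalytic if its graph is. In particular, algebraic maps, morphisms of affinoids, and the maps $\xi$ above are subanalytic. We use the following facts from \cite{Lip93,LR00}.
\begin{enumerate}
\item[(S1)] A subanalytic set is a finite union of analytic submanifolds. The largest dimension which occurs is its dimension.
\item[(S2)] Dimension is additive in products and does not increase under subanalytic maps. So it is preserved by injective ones.
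\item[(S3)] The closure of a subanalytic set is subanalytic of the same dimension.
\end{enumerate}

\section{\bf A nowhere density result for the multiplicative group}\label{sec:Gm}

For $t\in\C_p^d$, put $\nabla t=(t,wt,\dots,w^{m-1}t)\in\C_p^{md}$. The following lemma says that these $m$ vectors behave like independent variables.

\begin{lemma}\label{lem:nabla}
Let $K\subset\C_p$ be a closed subfield whose residue field has degree at least $m$ over $\F_p$. Let $\Sigma\subset\C_p^{md}$ be subanalytic of dimension less than $md$. Then $\nabla^{-1}(\overline\Sigma)$ is closed in $\C_p^d$, and it meets $K^d$ in a nowhere dense subset of $K^d$. This subset has measure zero if $[K:\Q_p]<\infty$.
\end{lemma}

\begin{proof}
The set is closed because $w$ is continuous. By (S1), (S3) and the separability of $\C_p$, there are countably many polydiscs $U_j\subset\C_p^{md}$, with non-zero analytic functions $F_j$ on them, whose zero sets cover $\overline\Sigma$. The sets
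\[
S_j=\{t\in K^d:\nabla t\in U_j,\ F_j(\nabla t)=0\}
\]
are closed in $K^d$. By Baire's theorem, it suffices to show that they have empty interior.

Suppose that $t_0$ is an interior point of $S_j$, and expand $F_j=\sum_aP_a$ into homogeneous polynomials around $\nabla t_0$. For $h\in K^d$ and all small $\lambda\in\Z_p$, we have $\sum_a\lambda^aP_a(\nabla h)=0$. Hence every $P_a$ vanishes on $\nabla(K^d)$. The embeddings $1,w,\dots,w^{m-1}$ of $K$ are distinct, since they are distinct on the residue field. By Dedekind's lemma, the $\Q_p$-vector space $\nabla(K^d)$ spans $\C_p^{md}$ over $\C_p$, so it is Zariski dense. Thus $F_j=0$, a contradiction.

If $[K:\Q_p]<\infty$, we have shown that $S_j$ is the zero set of a $\Q_p$-analytic function which vanishes on no ball. Such a set has measure zero.
\end{proof}

The next statement is not needed later, but it is the model for Section \ref{sec:main}.

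\begin{proposition}
Let $Z\subsetneq\mathbb G_m^d$ be a closed subvariety over $\C_p$, and put $N=\log\bigl(Z\cap(1+p^2\cO)^d\bigr)$. If $K\subset\C_p$ is a closed subfield of residue degree greater than $d^2$, then $\GL_d(\Q_p)\cdot N$ meets $K^d$ in a nowhere dense set.
\end{proposition}

\begin{proof}
Take $m=d^2+1$. If $t=\gamma y$ with $\gamma\in\GL_d(\Q_p)$ and $y\in N$, then $w^it=\gamma w^iy$, with the same $\gamma$ for every $i$. So $\nabla t$ lies in $\GL_d(\C_p)\cdot\prod_iw^iN$. This set has dimension at most $d^2+m(d-1)<md$, and Lemma \ref{lem:nabla} applies.
\end{proof}

\section{\bf The result on fields of definition of isogenies}\label{sec:result}

The preceding argument used only the points of $Z$ in a fixed affinoid. The next theorem will give a corresponding restriction for abelian varieties.

\begin{theorem}\label{thm:descent}
Let $Z\subset\cA_\Omega$ be a closed subvariety. There is a constant $c$ with the following property. Let $K_0\subset L\subset\Omega$ be any intermediate field. Let $A$ be an abelian variety over $L$ all of whose prime-to-$p$ torsion points are $L$-rational, and suppose that $A_\Omega$ is isogenous to a point of $Z(\Omega)$. Then there are a point $z\in Z(\Omega)$ and an isogeny $A_\Omega\to A_z$ whose kernel has at most $c$ conjugates under $\Gal(\Omega/L)$.
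\end{theorem}

The freedom to choose $z$ is essential, as the case $Z=\cA_\Omega$ shows. We will use the theorem through the following consequence.

\begin{corollary}\label{cor:eps}
Let $Z\subset\cA_{\C_p}$ be a closed subvariety, and let $e\geq1$. There is $\eps>0$ with the following property. If $A$ is an abelian variety over an extension of $K_0$ of degree at most $e$ which is isogenous over $\C_p$ to a point of $Z$, then $A$ is isogenous over $\C_p$ to an $\eps$-constant $A_z$ with $z\in Z(\C_p)$.
\end{corollary}

\begin{proof}
A point of $\cA(\C_p)$ which is isogenous to $A$ is defined over $\Omega$. So we may replace $Z$ by the Zariski closure of its $\Omega$-points, which is defined over $\Omega$.

Let $L$ be obtained from the field of definition of $A$ by adjoining $A[pn]$. Its degree over $K_0$ is bounded independently of $A$. By Raynaud's criterion $A$ is semistable over $L$, so $\Gal(\Omega/L)$ acts unipotently on $T_\ell A$ for $\ell\neq p$. The wild inertia subgroup $\mathcal P$ therefore fixes the prime-to-$p$ torsion. Theorem \ref{thm:descent}, applied over $\Omega^{\mathcal P}$, gives $z\in Z(\Omega)$ and an isogeny $A\to A_z$ whose kernel has at most $c$ conjugates under $\mathcal P$.

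The group $\Gal(\Omega/L)$ acts on $T_pA$ through a pro-$p$ group, so it has the same image as $\mathcal P$. Hence the $p$-primary part $Q$ of the kernel is defined over an extension of $L$ of degree at most $c$. By Lemma \ref{lem:constant}(1), $A/Q$ is $\eps$-constant for an $\eps$ which does not depend on $A$. By Lemma \ref{lem:constant}(2), so is $A_z$.
\end{proof}

\section{\bf The proof of Theorem \ref{thm:descent}}\label{sec:proof}

We argue by induction on $\dim Z$, starting from the empty variety. We may assume that $Z$ is irreducible. Fix an embedding $\Omega\subset\C$.

\subsection{The Hecke correspondences which preserve $Z$}
Let $\HH$ be the Siegel space of Hodge structures $h_\tau$ on $\Q^{2g}$. Let
\[
\Gamma\subset\Symp_{2g}(\Z)\qquad\text{and}\qquad\Lambda\subset\Symp_{2g}(\Z[1/p])
\]
be the principal congruence subgroups of level $n$. Let $\pi\colon\HH\to\Gamma\backslash\HH$ be the uniformization of the component of $\cA(\C)$ which contains $Z$. Choose an irreducible analytic component $Y$ of $\pi^{-1}(Z)$, and let $\Gamma_Y\subset\Lambda_Y$ be its stabilizers in $\Gamma$ and $\Lambda$. The group $\Gamma$ permutes the components of $\pi^{-1}(Z)$ transitively, and $\Gamma_Y$ is the monodromy group of the smooth locus of $Z$.

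Let $\bG$ be the generic Mumford--Tate group on $Y$. It is reductive, and it contains the Mumford--Tate group of every $\tau\in Y$. Let $\bH$ be the identity component of the Zariski closure of $\Gamma_Y$. By \cite[Theorem 1]{And92} and \cite[\S3]{Moo98}, $\bH$ is a normal subgroup of $\bG^{\rm der}$, and $Y$ lies in a single orbit $D$ of $\bH(\R)^+$. This orbit is the symmetric space of $\bH$.

Let $\bH_1$ be the product of the $\Q$-simple factors $\bH'$ of $\bH$ for which $\bH'(\R)^+$ preserves $Y$. Let $\bH_2$ be the product of the other factors. Then
\[
D=D_1\times D_2\qquad\text{and}\qquad Y=D_1\times Y_2.
\]
An element of $\Lambda_Y$ commensurates $\Gamma_Y$ and permutes the Hodge generic points of $Y$. So it normalizes $\bG$, $\bH$, $\bH_1$ and $\bH_2$, and it acts on $D_1$ and on $D_2$. We denote Lie algebras by gothic letters.

\begin{proposition}\label{prop:stab}
The image of $\Lambda_Y$ in $\GL\bigl((\mathfrak g/\mathfrak h_1)\otimes\Q_p\bigr)$ is relatively compact.
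\end{proposition}

\begin{proof}
Let $\Delta_0\subset\Delta$ be the images of $\Gamma_Y$ and $\Lambda_Y$ in the isometry group of $D_2$.

\emph{Step 1: $\Delta$ is discrete.} The Lie algebra of the isometry group is the sum of the non-compact simple ideals of $\mathfrak h_{2,\R}$. The Lie algebra of the closure of $\Delta$ is stable under $\Gamma_Y$, hence under $\bH$, so it is an ideal. Suppose that it is non-zero. Since $Y_2$ is closed, $Y$ is then preserved by a connected, non-compact, almost simple normal subgroup $S$ of $\bH_2(\R)^+$.

Let $\bH'$ be the $\Q$-simple factor of $\bH_2$ which contains $S$. The lattice $\Gamma'=\Gamma\cap\bH'(\R)^+$ is irreducible. So $\Gamma'S$ is dense in $\bH'(\R)^+$ modulo the compact factors \cite[Corollary 5.21]{Rag72}, and these factors act trivially on $D$. Since $\Gamma'SY$ lies in the closed set $\pi^{-1}(Z)$, so does $hY$ for every $h\in\bH'(\R)^+$. Each $hY$ is thus one of the countably many components of $\pi^{-1}(Z)$. The stabilizer of $Y$ is a closed subgroup of countable index in the connected Lie group $\bH'(\R)^+$, so it is the whole group. This contradicts the definition of $\bH_2$.

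\emph{Step 2: $\Delta_0$ has finite index in $\Delta$.} An algebraic subvariety of $\Gamma\backslash\HH$ has finite volume for the invariant metric. The map $\Gamma_Y\backslash Y\to Z$ is generically bijective, so $\Gamma_Y\backslash Y$ has finite volume. Almost every fibre of $\Gamma_Y\backslash Y\to\Delta_0\backslash Y_2$ is the quotient of $D_1$ by the same discrete group, namely the subgroup of $\Gamma_Y$ which acts trivially on $Y_2$. By Fubini's theorem, $\Delta_0\backslash Y_2$ has finite volume. By Step 1, $\Delta$ acts properly on $Y_2$, and it preserves the volume. Hence $[\Delta:\Delta_0]<\infty$.

\emph{Step 3.} Suppose that $\gamma\in\Lambda_Y$ acts trivially on $D_2$, and let $\tau\in Y$ be Hodge generic. Then $\gamma\tau\in\bH_1(\R)^+\tau$. So the automorphism of $\bG/\bH_1$ induced by $\gamma$ fixes the image of $h_\tau$. Its fixed subgroup is defined over $\Q$, and is therefore all of $\bG/\bH_1$. Thus the action of $\Lambda_Y$ on $\mathfrak g/\mathfrak h_1$ factors through $\Delta$. As $\Gamma_Y$ preserves a lattice in $\mathfrak g/\mathfrak h_1$, the proposition follows from Step 2.
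\end{proof}

\subsection{Compact subgroups of $\bG(\Q_p)$}
Let $\LL_0=\Z_p^{2g}$. We write $\|\cdot\|$ for the corresponding norm on $\Q_p^{2g}$ and for the operator norm. As $\bH_1$ is normal in the connected group $\bG$, conjugation gives a homomorphism $\bG\to\bH_1^{\rm ad}$.

\begin{lemma}\label{lem:conj}
There is a compact subset $\mathcal K\subset\bH_1^{\rm ad}(\Q_p)$ such that every compact subgroup of $\bH_1^{\rm ad}(\Q_p)$ can be conjugated into $\mathcal K$ by an element of $\bH_1(\Q)\cap\bH_1(\R)^+$.
\end{lemma}

\begin{proof}
We use standard facts from \cite[Chapters 3, 6 and 7]{PR94}. Every compact subgroup lies in a maximal one. The maximal ones are open and form finitely many conjugacy classes. Let $\widetilde\bH_1$ be the simply connected cover of $\bH_1$. The image of $\widetilde\bH_1(\Q_p)$ has finite index in $\bH_1^{\rm ad}(\Q_p)$, so there are also finitely many classes under $\widetilde\bH_1(\Q_p)$. Let $\mathcal K$ be the union of a set of representatives. We conclude because $\widetilde\bH_1(\Q)$ is dense in $\widetilde\bH_1(\Q_p)$ and $\widetilde\bH_1(\R)$ is connected.
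\end{proof}

\begin{lemma}\label{lem:bounded}
There is $R\geq1$ such that $\|x\|\leq R$ for every $x\in\bG(\Q_p)$ with the following three properties.
\begin{enumerate}
\item[(a)] The element $x$ lies in a compact subgroup of $\bG(\Q_p)$.
\item[(b)] Its image in $\bH_1^{\rm ad}(\Q_p)$ lies in $\mathcal K$.
\item[(c)] We have $x\LL_0\in\Lambda_Y\LL_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (c) we can write $x=\gamma y$ with $\gamma\in\Lambda_Y$ and $y\in\GL_{2g}(\Z_p)$. The element $y$ normalizes $\bG$ and $\bH_1$, so it preserves the lattice in $(\mathfrak g/\mathfrak h_1)\otimes\Q_p$ which comes from the integral matrices. By Proposition \ref{prop:stab}, the action of $x$ on $\mathfrak g/\mathfrak h_1$ is bounded independently of $x$. By (b), the same is true on $\mathfrak h_1$.

Since $\bG$ is reductive, we have $\mathfrak g\cong\mathfrak h_1\oplus\mathfrak g/\mathfrak h_1$ as representations. So the image of $x$ in $\bG^{\rm ad}(\Q_p)$ lies in a fixed compact set. By (a), its image in the torus $\bG^{\rm ab}(\Q_p)$ lies in the unique maximal compact subgroup. The morphism $\bG\to\bG^{\rm ad}\times\bG^{\rm ab}$ is finite, hence proper on $\Q_p$-points, and the lemma follows.
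\end{proof}

The next lemma turns an element of very large norm into one of moderately large norm. Put $R'=(p^3R)^{2g}$.

\begin{lemma}\label{lem:power}
Let $x\in\GL_{2g}(\Q_p)$ preserve some lattice and act trivially on it modulo $p^2$. If $\|x\|>R$, then $R<\|x^{p^j}\|\leq R'$ for some $j\geq0$.
\end{lemma}

\begin{proof}
We have $x^{p^j}\to1$. Replacing $x$ by the last of these powers which has norm greater than $R$, we may assume that $\|x^p\|\leq R$. Write $x^p=1+p^3y$. Then $y$ preserves a lattice, so its characteristic polynomial has coefficients in $\Z_p$. Also $\|y\|\leq p^3R$. We have
\[
x=\sum_{a\geq0}\binom{1/p}{a}p^{3a}y^a,
\]
because the two sides commute, have the same $p$-th power, and are congruent to $1$ modulo $p^2$ on the given lattice. The coefficients lie in $\Z_p$ and tend to $0$. By the Cayley--Hamilton theorem, $x$ is a $\Z_p$-linear combination of $1,y,\dots,y^{2g-1}$. Hence $\|x\|\leq R'$.
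\end{proof}

\subsection{The exceptional subvariety}
Let $\LL\subset\Q_p^{2g}$ be a self-dual lattice. For $\tau\in\HH$, let $\pi_\LL(\tau)\in\cA(\C)$ be the point with Hodge structure $h_\tau$, with lattice $\Z[1/p]^{2g}\cap\LL$, and with the polarization and level structure inherited from $\pi(\tau)$. By strong approximation, $\LL=\gamma\LL_0$ for some $\gamma\in\Lambda$, and then $\pi_\LL=\pi\circ\gamma^{-1}$. Put
\[
Y_\LL=\{\tau\in Y:\pi_\LL(\tau)\in Z\}.
\]
If $Y_\LL=Y$, then $\gamma^{-1}Y$ is a component of $\pi^{-1}(Z)$. So it equals $\delta Y$ for some $\delta\in\Gamma$, and $\LL=\gamma\delta\LL_0$ lies in $\Lambda_Y\LL_0$.

Suppose that $Y_\LL\neq Y$. The maps $\pi$ and $\pi_\LL$ factor through algebraic morphisms from a finite covering of $\Gamma\backslash\HH$. The image of $Y$ in this covering is an irreducible variety which is finite over $Z$, and the image of $Y_\LL$ is a proper closed subvariety of it. Hence $\pi(Y_\LL)$ is a proper closed subvariety of $Z_\C$.

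Let $\mathcal L$ be the finite set of self-dual lattices contained in the ball of radius $R'$. Let $Z_1\subsetneq Z$ be the Zariski closure of the $\Omega$-points of the sets $\pi(Y_\LL)$, for those $\LL\in\mathcal L$ with $Y_\LL\neq Y$. We have shown that
\begin{equation}\label{eq:good}
\LL\in\mathcal L,\quad\tau\in Y_\LL,\quad\pi(\tau)\in Z(\Omega)\setminus Z_1\quad\Longrightarrow\quad\LL\in\Lambda_Y\LL_0.
\end{equation}

\subsection{Galois conjugates as Hecke translates}
\begin{proof}[Proof of Theorem \ref{thm:descent}]
Let $L_1$ be a finite extension of $K_0$ over which $Z$ is defined. Let $L$ and $A$ be as in the statement. Let $\mathcal U\subset\Gal(\Omega/L)$ be the subgroup which fixes $L_1$ and $A[p^2]$. Its index is bounded independently of $L$ and $A$.

Choose $z\in Z(\Omega)$, a quasi-isogeny $\phi\colon A_\Omega\to A_z$, and a point $\tau\in Y$ above $z$. The choice of $\tau$ identifies $T_pA_z$ with $\LL_0$. We obtain a representation
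\[
\rho\colon\mathcal U\to\GL_{2g}(\Q_p),\qquad\rho(\sigma)=\phi\circ\sigma\circ\phi^{-1}.
\]

\emph{Step 1: $\rho$ takes values in $\bG(\Q_p)$.} Hodge classes on abelian varieties are absolute Hodge \cite[Proposition 2.9 and Theorem 2.11]{Del82}. So $\mathcal U$ acts on the rational Hodge classes in $H_1(A)^{\otimes a}\otimes H^1(A)^{\otimes a}$, compatibly with all the \'etale realizations. It acts trivially on $T_\ell A$ for $\ell\neq p$, so it fixes these classes. Hence $\rho$ takes values in the Mumford--Tate group of $\tau$, which lies in $\bG$.

\emph{Step 2: the choice of $z$.} An element $h\in\bH_1(\Q)\cap\bH_1(\R)^+$ preserves $Y$ and defines a quasi-isogeny $A_{\pi(\tau)}\to A_{\pi(h\tau)}$. Replacing $(\tau,\phi)$ by $(h\tau,h\phi)$ gives another point of $Z(\Omega)$, and replaces $\rho$ by $h\rho h^{-1}$. By Lemma \ref{lem:conj}, we may therefore assume that the image of $\rho(\mathcal U)$ in $\bH_1^{\rm ad}(\Q_p)$ lies in $\mathcal K$. If the new point $z$ lies in $Z_1$, we apply the induction hypothesis to $Z_1$. So assume that $z\notin Z_1$.

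\emph{Step 3: for $\sigma\in\mathcal U$ we have $\sigma z=\pi_{\rho(\sigma)\LL_0}(\tau)$.} Consider the quasi-isogeny
\[
\mu=\phi\circ({}^\sigma\phi)^{-1}\colon A_{\sigma z}\to A_z.
\]
On rational Tate modules we have $\mu\circ\sigma=\phi\circ\sigma\circ\phi^{-1}$. This is the identity at $\ell\neq p$, and it is $\rho(\sigma)$ at $p$. So $\mu$ identifies the prime-to-$p$ Tate modules and the level structures, and it carries $T_pA_{\sigma z}$ to $\rho(\sigma)\LL_0$.

The group $\mathcal U$ acts trivially on $V_\ell A$ for $\ell\neq p$, and also on $V_\ell A^\vee$, since $A^\vee$ is $L$-isogenous to $A$. It therefore fixes $\Hom(A_\Omega,A_\Omega^\vee)\otimes\Q$, and in particular the pull-back by $\phi$ of the polarization of $A_z$. This means that $\mu$ respects the principal polarizations, which proves the claim.

\emph{Step 4: $\|\rho(\sigma)\|\leq R$ for all $\sigma\in\mathcal U$.} Suppose not. By Lemma \ref{lem:power}, there is $\sigma\in\mathcal U$ with $R<\|\rho(\sigma)\|\leq R'$. The lattice $\LL=\rho(\sigma)\LL_0$ then lies in $\mathcal L$. Since $\sigma z\in Z$, Step 3 shows that $\tau\in Y_\LL$. By \eqref{eq:good}, we have $\LL\in\Lambda_Y\LL_0$. Now $\rho(\sigma)$ satisfies all three conditions of Lemma \ref{lem:bounded}, so $\|\rho(\sigma)\|\leq R$. This is a contradiction.

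It follows that the $\mathcal U$-orbit of the lattice $\phi^{-1}\LL_0\subset V_pA$ has at most $\#\mathcal L$ elements. Multiply $\phi$ by an integer, so that it becomes an isogeny. The $p$-primary part of its kernel is $\phi^{-1}\LL_0/T_pA$, and the prime-to-$p$ part is $L$-rational. The kernel thus has at most $\#\mathcal L\cdot[\Gal(\Omega/L):\mathcal U]$ conjugates.
\end{proof}

\section{\bf A nowhere density result for abelian varieties}\label{sec:main}

In this section we prove the results stated in the introduction. We first bound the set of configurations which come from $Z$. The excess over $m\dim Z$ in this bound does not depend on $m$.

\begin{proposition}\label{prop:thin}
Let $Z\subset\cA_{\C_p}$ be a closed subvariety, and fix $m$ and $\eps$. There is a subanalytic set $\Pi\subset\Gr^m$ with
\[
\dim\Pi<m\dim Z+5g^2
\]
which contains $\kappa(A_z)$ for every $z\in Z(\C_p)$ such that $A_z$ is $\eps$-constant.
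\end{proposition}

\begin{proof}
It suffices to treat the points $z\in\cA_\Xi$ for one of the finitely many charts of \S\ref{sub:charts}. Let $\Xi^{(i)}$ and $\cM^{(i)}$ be the conjugates of $\Xi$ and $\cM$ by $w^i$, and let $\Fr^i\colon\Xi_k\to\Xi^{(i)}_k$ be the relative Frobenius. Put
\[
\mathcal T=\Bigl\{(\eta_0,\dots,\eta_{m-1})\in\prod_i\Xi^{(i)}(\cO):\eta_i\equiv\Fr^i(\eta_0)\pmod{p^\eps}\Bigr\}.
\]
This is the set of $\cO$-points of finitely many affine formal schemes $\operatorname{Spf}R$, with $R$ flat and topologically of finite type over $\cO$. Indeed, cover $\Xi$ by affine opens on whose completions $\DD(\cM[p^\infty])$ is free. If $a_j$ are coordinates on one of them, we obtain $R$ by adjoining the functions $\bigl(a_j^{(i)}(\eta_i)-a_j(\eta_0)^{p^i}\bigr)/p^\eps$ and completing.

Over $R/p^\eps$, the $1$-motive $\eta_i^*\cM^{(i)}$ is the $i$-th Frobenius twist of $\eta_0^*\cM$. So there is a Frobenius isogeny $\eta_0^*\cM\to\eta_i^*\cM^{(i)}$ modulo $p^\eps$. Using \eqref{eq:crystal}, we transport the Hodge filtrations of all the $\eta_i^*\cM^{(i)}$ to the free module $\DD(\eta_0^*\cM[p^\infty])(R)[1/p]$. This gives an analytic map to $\Gr^m$ on each piece of $\mathcal T$. Making the pieces disjoint, we obtain a subanalytic map $\theta\colon\mathcal T\to\Gr^m$.

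Let $N=\xi(Z\cap\cA_\Xi)$. The sets $w^iN\subset\Xi^{(i)}(\C_p)$ are subanalytic of dimension at most $\dim Z$. By (S2), the set
\[
\mathcal T_Z=\mathcal T\cap\bigl\{(s^{-1}y_0,\dots,s^{-1}y_{m-1}):s\in E(\C_p),\ y_i\in w^iN\bigr\}
\]
has dimension at most $m\dim Z+g(g+1)/2$. Put $\Pi=\PGL_{2g}(\C_p)\cdot\theta(\mathcal T_Z)$. Since $g(g+1)/2+4g^2-1<5g^2$, it satisfies the required bound.

Now let $z\in Z\cap\cA_\Xi$ with $A_z$ being $\eps$-constant, and put $\eta_i=w^i\xi_0(z)$. By \S\ref{sub:charts}, the coordinates of $\xi_0(z)$ are congruent to Teichm\"uller representatives modulo $p^\eps$. So $(\eta_i)\in\mathcal T$. Because $w$ fixes every $p^r$, equation \eqref{eq:xi} gives
\[
p^{\nu(z)}\cdot\eta_i=w^i\xi(z)\in w^iN,
\]
with the same element $p^{\nu(z)}$ for all $i$. Thus $(\eta_i)\in\mathcal T_Z$.

At this point of $\mathcal T$ we have $\eta_i^*\cM^{(i)}=w^iM(A_z)$. The isogeny used to define $\theta$ specializes to the Frobenius isogeny of the special fibre, and it is constant modulo a small power of $p$. By the description at the end of \S\ref{sub:crystal}, $\theta((\eta_i))$ lies in the orbit $\kappa(A_z)$. Hence $\kappa(A_z)\subset\Pi$.
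\end{proof}

\begin{theorem}\label{thm:local}
Let $K\subset\C_p$ be a closed subfield whose residue field has degree at least $5g^2$ over $\F_p$. Let $Z\subset\cA_{\C_p}$ be a closed subvariety, let $d>\dim Z$, and let $f\colon\cO^d\to\cA(\C_p)$ be an analytic immersion of the unit polydisc. Let $J_\eps$ be the set of $t\in\cO^d$ such that $A_{f(t)}$ is isogenous to an $\eps$-constant $A_z$ with $z\in Z(\C_p)$.

Then the closure of $J_\eps$ meets $\cO_K^d$ in a nowhere dense subset of $\cO_K^d$, which has measure zero if $[K:\Q_p]<\infty$.
\end{theorem}

\begin{proof}
The statement is local, so we may work on a small polydisc $U$ around a point of $\cO_K^d$. After shrinking $U$, the image $f(U)$ lies in one set $\cA_\Xi$, the function $\nu\circ f$ is constant, and $\xi_0\circ f$ is an analytic immersion which is constant modulo $p$. The $1$-motives $M(A_{f(t)})$, for $t\in U$, then all have the same special fibre. So the pairs $(D(A_{f(t)}),\Phi)$ are all equal, and we fix a basis of this space.

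The map $\psi\colon U\to\Gr$, $t\mapsto\Fil(A_{f(t)})$, is the composition of three maps: the immersion $\xi_0\circ f$, the closed immersion into the deformation space from \S\ref{sub:charts}, and the Grothendieck--Messing period map. The last of these is \'etale \cite[Proposition 5.17]{RZ96}. So $\psi$ is an analytic immersion, and it is injective after shrinking $U$ again.

Take $m=5g^2$. The maps $\psi_i=\Phi^i\circ\psi\circ w^{-i}\colon w^iU\to\Gr$ are analytic and injective. Let $\Psi\colon\prod_iw^iU\to\Gr^m$ be their product. By definition, $\Psi(\nabla t)\in\kappa(A_{f(t)})$ for every $t\in U$.

Let $\Pi$ be as in Proposition \ref{prop:thin}, and put $\Sigma=\Psi^{-1}(\Pi)$. By (S2),
\[
\dim\Sigma<m\dim Z+m\leq md.
\]
Since $\kappa$ is an isogeny invariant, we have $J_\eps\cap U\subset\nabla^{-1}(\Sigma)$. Lemma \ref{lem:nabla} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
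We may assume that $\cB'$ has relative dimension $g$. After stratifying $Z$ and passing to finite covers, $\cB'$ is isogenous to a principally polarized family with level $n$ structure. Replacing $Z$ by the closure of its image, we may thus assume that $Z$ is a closed subvariety of $\cA_{\C_p}$.

The Kodaira--Spencer map of $\cB$ is injective outside a proper closed subvariety of $X$. The $K$-points of this subvariety are nowhere dense, and have measure zero if $[K:\Q_p]<\infty$. Around any other $K$-point, choose a polydisc defined over $K$. A finite \'etale cover splits over $\C_p$ on a small enough polydisc. So, after shrinking, $\cB$ is isogenous on this polydisc to a principally polarized family with level $n$ structure, whose classifying map $f$ is an immersion.

Let $\eps$ be given by Corollary \ref{cor:eps}. The points of $I_e$ in the polydisc lie in $J_\eps$, and Theorem \ref{thm:local} applies. The last assertion follows because $K$ is contained in a finite extension of $K_0$.
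\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
After adding level structures, we may again assume that $Z\subset\cA_{\C_p}$. The $\Omega$-points of $X$ are dense in $X(\C_p)$. So every non-empty open subset of $X(\C_p)$ contains a polydisc which is defined over a finite extension $K'$ of $K_0$, and on which $\cB$ is classified by an immersion $f$.

Shrink the polydisc so that $\xi_0\circ f$ is constant modulo $p$. Then all the $A_{f(t)}$ are $\eps$-constant for a single $\eps$. By Lemma \ref{lem:constant}(2), the set in question meets the polydisc inside $J_\eps$. By Theorem \ref{thm:local} for $K'$, the set $J_\eps$ is not dense in the polydisc.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Zarhin's trick, we may choose a Siegel embedding for which the level subgroup preserves a self-dual lattice. It gives a principally polarized abelian scheme $\cB$ over $\Sh$ with injective Kodaira--Spencer map. Points related by a Hecke correspondence have isogenous fibres. For a prime-to-$p$ correspondence, the isogeny can be taken of degree prime to $p$. Apply Theorems \ref{thm:A} and \ref{thm:B} to each connected component of $\Sh_K$, with $\cB'=\cB|_Z$.
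\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Enlarging $Z$, we may assume that it is defined over $\Q$. Apply Theorem \ref{thm:A} to the components of $\cA_{K_0}$. We find a point $x_1$ in the given open set which lies outside the closure of $I_e$. So $I_e$ contains no point congruent to $x_1$ modulo $p^N$, for some $N$. A point over a number field, viewed in $\cA(\C_p)$ through a place of ramification index at most $e$, has ramification at most $e$. The corollary follows.
\end{proof}

\begin{remark}
Points $x$ as in Corollary \ref{cor:D} exist, because algebraic points are dense in $\cA(W)$. We thus obtain a proof of the existence of abelian varieties over $\overline\Q$ isogenous to no Jacobian which uses neither heights nor complex multiplication. It shows that they can be chosen to approximate any given point of $\cA(W)$.
\end{remark}

\end{document}
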